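\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Rw}{\R_\omega}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}}
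\newcommand{\at}{\mathrm{at}}
\newcommand{\Arf}{\mathrm{Arf}}

\begin{document}

\title{Flux and the Grothendieck group of the Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed symplectic Calabi--Yau manifold. We extract from the flux of a Lagrangian brane an invariant of its class in the Grothendieck group of the Fukaya category. It follows that very general deformations of a Lagrangian torus have linearly independent classes. This strengthens a theorem of Sheridan and Smith, and removes its hypotheses on the dimension and on the existence of a mirror. When $X$ is a K3 surface we compute the graded Lagrangian cobordism group, and deduce that twice any relation among Lagrangians in the Grothendieck group comes from an embedded cobordism.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $(X,\omega)$ be a symplectic Calabi--Yau manifold, by which we mean a closed connected symplectic manifold of dimension $2n$ with trivialised canonical bundle. A \emph{brane} is a closed connected Lagrangian $L\subset X$ with a grading and a spin structure. We work with the strictly unobstructed Fukaya category $\F(X)$ over the Novikov field $\Lambda=\C(\!(q^{\R})\!)$. An object is a brane together with a rank one unitary local system and a tame almost complex structure for which the brane bounds no non-constant disc and meets no non-constant sphere. For $n\le 2$ every brane underlies an object. We write
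\[ K^{br}(X)\subset K(X):=K\big(\F(X)^{perf}\big) \]
for the subgroup generated by the objects of $\F(X)$ inside the Grothendieck group of the split-closure.

Mumford \cite{Mum} showed that the group of $0$-cycles on a complex algebraic K3 surface is infinite-dimensional. Sheridan and Smith \cite[Theorem A]{SS} carried this across the mirror. They take a Maslov-zero Lagrangian torus $T$ in a symplectic K3 surface $X$, and assume an equivalence between $\F(X)^{perf}$ and the derived category of an algebraic K3 surface which sends $T$ to a point. Their conclusion is that no countable subset of $K(X)$ contains the classes of all Maslov-zero tori near $T$. The hypothesis holds for certain symplectic forms on the mirror quartic and mirror double plane \cite{SSK3}, and Hacking and Keating \cite{HK} have since proved mirror symmetry for all K3 surfaces with integral K\"ahler class.

For Lagrangian cobordism groups, analogous statements follow from flux alone \cite[\S7]{SS}; see also \cite[Appendix D]{MB}. These do not imply anything about $K(X)$, because the Biran--Cornea homomorphism \cite{BC}
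\[ \eta:\Cob^{unob}(X)\longrightarrow K(X) \]
from the unobstructed cobordism group might have a large kernel. We show that the flux constraints nevertheless hold in $K(X)$.

\subsection{Nearby Lagrangians}
Small Lagrangian deformations $L(\alpha)$ of a brane $L$ are parametrized, up to Hamiltonian isotopy, by their flux $\alpha$ in a neighbourhood $\cU_L$ of $0\in H^1(L;\R)$. If $L$ underlies an object then so does $L(\alpha)$, after shrinking $\cU_L$: push the almost complex structure forward by a $C^1$-small diffeomorphism taking $L$ to $L(\alpha)$. Consider the form
\[ \Omega(\alpha_1,\dots,\alpha_n)=\int_L\alpha_1\cup\dots\cup\alpha_n \]
on $H^1(L;\R)$. It is non-zero for tori and for surfaces of positive genus.

\begin{main}\label{thm:A}
Let $X$ be a symplectic Calabi--Yau manifold, $L$ an object of $\F(X)$ with $\Omega\ne0$, and $H\subset K(X)$ a countable subgroup. Make each $L(\alpha)$ into an object in any way.
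\begin{enumerate}
\item The set of $\alpha\in\cU_L$ for which $H$ contains a non-zero multiple of $[L(\alpha)]$ lies in a countable union of proper affine subspaces. Each of these is parallel to a rational subspace on which $\Omega$ vanishes.
\item Every non-empty open subset of $\cU_L$ contains continuum many $\alpha$ whose classes $[L(\alpha)]$ are linearly independent in $(K(X)/H)\otimes\Q$.
\end{enumerate}
\end{main}

In particular the conclusion of \cite[Theorem A]{SS} holds for every Maslov-zero torus in every symplectic K3 surface. We do not assume that $\F(X)$ is non-degenerate or finitely split-generated.

\subsection{The flux symbol}
Theorem \ref{thm:A} comes from an explicit invariant. Let $P\subset\R$ be the $\Q$-span of the periods of $\omega$, and put $\Rw=\R/P$. Exterior powers of $\Rw$ are taken over $\Q$. Modulo $P$, integration of $\omega$ is a coboundary, so we may fix a smooth singular cochain $\theta\in C^1(X;\Rw)$ with $\delta\theta=\omega$. Its restriction to a brane is closed, and defines the \emph{action class}
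\[ a_L\in H^1(L;\Rw),\qquad\text{which satisfies}\quad a_{L(\alpha)}=a_L+\alpha. \]
If $X$ is simply connected, $a_L(\gamma)$ is the area of any disc with boundary $\gamma$. The \emph{flux symbol} $\s(L)\in\ext^n\Rw$ is characterised by
\[ \langle\s(L),\phi_1\wedge\dots\wedge\phi_n\rangle=\Omega(\phi_1a_L,\dots,\phi_na_L) \]
for all $\Q$-linear maps $\phi_i:\Rw\to\Q$. For a surface with symplectic basis $A_j,B_j$ of $H_1$, this says $\s(L)=\sum_j a_L(A_j)\wedge a_L(B_j)$.

\begin{main}\label{thm:B}
There is a homomorphism $\s:K^{br}(X)\to\ext^n\Rw$ sending the class of each object of $\F(X)$ to the flux symbol of its underlying brane. It is surjective if some object has $\Omega\neq 0$.
\end{main}

For surfaces the symbol also constrains objects which need not be geometric. Call an object $S$ \emph{rigid} if $\Hom^1(S,S)=0$; spherical objects are rigid.

\begin{cor}\label{cor:rank}
Let $n=2$ and $E\in\F(X)^{perf}$. Suppose that a non-zero multiple of $[E]$ equals $z\in K^{br}(X)$ modulo classes of rigid objects. Then $\dim\Hom^1(E,E)$ is at least the rank of the bivector $\s(z)$.
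\end{cor}

\begin{rmk}
Taking $E=0$ gives an explicit test. If the two periods of $a_T$ on a torus $T$ are linearly independent in $\Rw$, then no non-zero multiple of $[T]$ is generated by spherical objects. Thus $[T]$ lies outside the counterpart of the Beauville--Voisin ring considered in \cite{SS}.

For a sum $z$ of $k$ very general parallel tori, the Corollary gives $\dim\Hom^1(E,E)\ge2k$. This is sharp, as their direct sum shows. Compare the theorem of Shen, Yin and Zhao \cite{SYZ}, which bounds the position of $c_2(E)$ in O'Grady's filtration by $\frac12\dim\mathrm{Ext}^1(E,E)$.
\end{rmk}

\subsection{Cobordism groups}
Now let $X$ be a symplectic K3 surface. As in \cite[\S7.1]{SS}, $\Cob(X)$ is the abelian group generated by branes, modulo the relations given by embedded graded spin Lagrangian cobordisms in $\C\times X$. No unobstructedness is required. Write $\Arf(L)$ for the Arf invariant of the spin structure.

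\begin{main}\label{thm:C}
For a symplectic K3 surface $X$, the map
\[ \Cob(X)\longrightarrow H_2(X;\Z)\oplus\ext^2\Rw\oplus\Z/2,\qquad L\mapsto\big([L],\s(L),\Arf(L)\big) \]
is an injective homomorphism. If $X$ contains a brane of positive genus, the image contains the last two summands.
\end{main}

Together with Theorem \ref{thm:B} this gives a converse to the theorem of Biran and Cornea, with cobordisms which are allowed to be obstructed.

\begin{cor}\label{cor:converse}
Let $L_j$ be objects of $\F(X)$, for $X$ a symplectic K3 surface. If $\sum n_j[L_j]=0$ in $K(X)$, then $2\sum n_jL_j=0$ in $\Cob(X)$. The factor $2$ can be dropped precisely when $\sum n_j\Arf(L_j)=0$.
\end{cor}

\begin{rmk}
Sheridan and Smith ask in \cite[\S1.3]{SS} whether rational Lagrangians have a very large or a very small cobordism group when $[\omega]$ is rational. Such Lagrangians have $a_L=0$, so by Theorem \ref{thm:C} they span a finitely generated subgroup of $\Cob(X)$.
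\end{rmk}

It is suggested in \cite[\S1.3]{SS} that $\eta$ should be a rational isomorphism onto $K^{br}(X)$ when $X$ has a projective mirror. This depends on how local systems are treated. Let $\Cob^{loc}(X)$ be the variant of $\Cob(X)$ in which branes and cobordisms carry unitary local systems of finite rank, compatibly along the ends.

\begin{main}\label{thm:D}
Let $T$ be a Maslov-zero Lagrangian torus in a symplectic K3 surface $X$.
\begin{enumerate}
\item For some local system $\xi$, no non-zero multiple of $[T,\xi]\in K(X)$ is generated by objects with trivial local systems.
\item Suppose that $a_T\ne0$, and that an equivalence between $\F(X)^{perf}$ and the derived category of an algebraic K3 surface over $\Lambda$ sends $T$ to a point. Then there are rank one local systems $\xi_i,\xi_i'$ such that $\sum_i(T,\xi_i)-\sum_i(T,\xi_i')$ vanishes in $K(X)$ but has infinite order in $\Cob^{loc}(X)$.
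\end{enumerate}
\end{main}

The hypotheses of (2) hold on the mirror quartic and mirror double plane with ambient-irrational K\"ahler forms. There every Maslov-zero torus goes to a point under some equivalence \cite[\S1.3]{SS}, and a small flux makes $a_T\ne0$. So $\eta$ is not rationally surjective if $\Cob^{unob}(X)$ is defined without local systems, and it is not rationally injective if its relations come from cobordisms carrying local systems as above.

\begin{rmk}
We do not decide whether $\eta$ is injective on branes without local systems, or when cobordisms may carry bounding cochains. For $n\ge3$ we also do not treat the larger Fukaya category of \cite{AFOOO}, whose objects may bound discs.
\end{rmk}

\subsection{Comments on the proofs}
A linear map $\phi:\Rw\to\Q$ defines a derivation $q^\lambda\mapsto\phi(\lambda)q^\lambda$ of $\Lambda$. By Stokes' theorem, differentiating the structure constants of $\F(X)$ along it amounts to twisting each brane by an infinitesimal local system with holonomy $\phi a_L$. This is an infinitesimal form of Fukaya's Galois symmetry \cite{Fuk}. It produces an operator on Hochschild homology, provided the latter is taken over $\Q$ rather than over $\Lambda$. We apply $n$ such operators to the Chern character and then use the open--closed map.

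The model for this is the detection of $0$-cycles by absolute K\"ahler differentials, as in the work of Bloch \cite{Blo} and Green--Griffiths \cite{GG}. For $n=1$ the flux symbol is essentially the area invariant of curves used by Abouzaid \cite{Abo} and Haug \cite{Hau}. Related characteristic classes of Lagrangians go back to Reznikov \cite{Rez}.

Theorem \ref{thm:C} has two ingredients. Immersed cobordisms are governed by a bordism group; this method is due to Eliashberg and, for non-exact manifolds, to Rathel-Fournier \cite{RF}. We then remove double points without disturbing the grading, using the flexibility results of Eliashberg--Murphy \cite{EM} and Ekholm--Eliashberg--Murphy--Smith \cite{EEMS}. This step is special to cobordisms of dimension three.

\subsection{Plan}
Section \ref{sec:alg} contains the algebra, and Section \ref{sec:jets} applies it to the Fukaya category. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:proofs}, Theorem \ref{thm:C} in Section \ref{sec:cob}, and Theorem \ref{thm:D} in Section \ref{sec:loc}. Throughout, $\pm$ in a cohomological formula denotes a sign depending only on $n$ and on degrees.

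\section{Atiyah classes in $A_\infty$ categories}\label{sec:alg}

\subsection{The Chern character}
Let $\cC$ be a cohomologically unital $A_\infty$ category over $\Lambda$. We may regard it as a category over $\Q$, and form its Hochschild homology $HH_\bullet(\cC/\Q)$ using tensor products over $\Q$. We grade this cohomologically. There is a natural map $p:HH_\bullet(\cC/\Q)\to HH_\bullet(\cC/\Lambda)$.

Over either field, $\cC^{perf}$ is split-generated by $\cC$. By Morita invariance, the inclusion of chains of length zero therefore gives a map
\[ \iota_E:\Hom^\bullet(E,E)\to HH_\bullet(\cC^{perf}/\Q)\cong HH_\bullet(\cC/\Q) \]
for each $E\in\cC^{perf}$. The composite $p\circ\iota_E$ is $\Lambda$-linear. Sending $E$ to the image $\iota_E(e_E)$ of its unit defines a homomorphism
\[ \ch:K(\cC^{perf})\to HH_0(\cC/\Q). \]
See \cite{Kel,She} for Morita invariance and the Chern character.

\subsection{Jet bimodules}

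\begin{defn}
A \emph{jet bimodule} is a $\Q$-linear $\cC$-bimodule $\cM$ together with strict bimodule maps
\begin{equation}\label{eq:jet}
0\to\cC_\Delta\to\cM\to\cC_\Delta\to0
\end{equation}
which form an exact sequence on each pair of objects. Here $\cC_\Delta$ is the diagonal bimodule.
\end{defn}

Taking Hochschild chains over $\Q$ with coefficients in \eqref{eq:jet} gives a short exact sequence of complexes. We denote its connecting map by
\[ \mathsf{a}_\cM:HH_\bullet(\cC/\Q)\to HH_{\bullet+1}(\cC/\Q). \]

\begin{lem}\label{lem:atiyah}
\begin{enumerate}
\item For $C\in\cC$ we have $\mathsf a_\cM\circ\iota_C=\pm\,\iota_C\circ\delta_C$, where $\delta_C$ is the connecting map of
\[ 0\to\hom(C,C)\to\cM(C,C)\to\hom(C,C)\to0. \]
\item For $E\in\cC^{perf}$ there is a class $\at_\cM(E)\in\Hom^1(E,E)$ such that $\mathsf a_\cM(\iota_E(x))=\pm\,\iota_E(\at_\cM(E)\cdot x)$ for all $x$.
\end{enumerate}
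\end{lem}

\begin{proof}
Chains of length zero at $C$ form a subcomplex, functorially in strict bimodule maps. So (1) is naturality of connecting maps.

The sequence \eqref{eq:jet} is classified by a degree one endomorphism of the $\Q$-linear bimodule $\cC_\Delta$, and this endomorphism induces $\mathsf a_\cM$. Restriction of bimodules from $\cC^{perf}$ to $\cC$ is a quasi-equivalence which respects diagonals and Hochschild homology. Hence $\mathsf a_\cM$ is also induced by an endomorphism of the diagonal bimodule of $\cC^{perf}$. That endomorphism acts on chains of length zero through its linear term. On $\Hom^\bullet(E,E)$ the linear term is a module map, so up to sign it is multiplication by the image of $e_E$. This proves (2).
\end{proof}

\section{Jets of Lagrangian branes}\label{sec:jets}

\subsection{The Fukaya category}
We use the construction of $\F(X)$ by Hamiltonian perturbations; see \cite[\S8c]{SeiQ} and \cite[\S2.5]{SSGP}. Since $c_1=0$, sphere bubbling has codimension two, and classical transversality suffices for every $n$. The construction allows local systems of any finite rank, and we will use rank two as an auxiliary device.

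Write $\Lambda_0$ for the valuation ring, $\Lambda_{>0}$ for its maximal ideal and $U_\Lambda$ for its units. For each object $(L,\xi)$, choose a generator of every fibre of $\xi$, with no continuity requirement. Parallel transport along a path $\gamma$ in $L$ then becomes a scalar $\xi(\gamma)\in U_\Lambda$.

The space $\hom(L_0,L_1)$ has a basis of Hamiltonian chords from $L_0$ to $L_1$, and
\begin{equation}\label{eq:mu}
\mu^d(x_d,\dots,x_1)=\sum_{x_0}\sum_u \mathrm{sgn}(u)\,q^{E(u)}\,\xi_d(\gamma_d)\cdots\xi_0(\gamma_0)\;x_0.
\end{equation}
Here $u$ runs over rigid polygons with inputs $x_1,\dots,x_d$ and output $x_0$, and $\gamma_j\subset L_j$ are the boundary arcs of $u$. The energy has the form
\[ E(u)=\int u^*\omega+\sum_{j\ge1}h(x_j)-h(x_0), \]
where $h$ is a real function on chords determined by the Hamiltonians.

We use two standard facts. In both, the absence of non-constant discs rules out quantum corrections.

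\begin{enumerate}
\item[(F1)] For local systems $\mathcal E_0,\mathcal E_1$ on the same brane $L$, with the same almost complex structure, the PSS map is a quasi-isomorphism from the Morse complex of $L$ with coefficients in $\Hom(\mathcal E_0,\mathcal E_1)$ to the Floer complex. It commutes with maps of local systems, and sends the identity to the unit.
\item[(F2)] There is a $\Lambda$-linear open--closed map $\OC:HH_\bullet(\F(X)/\Lambda)\to H^{\bullet+n}(X;\Lambda)$. For an object $i:L\hookrightarrow X$, its restriction to $\Hom^\bullet(L,L)\cong H^\bullet(L;\Lambda)$ is $\pm i_!$, the Gysin map. Compare \cite[\S2.5]{SSGP} and \cite[Lemma 5.13]{SSK3}.
\end{enumerate}

\subsection{Differentiating the structure maps}
Let $\phi:\Rw\to\Q$ be $\Q$-linear, and regard it also as a function on $\R$. Let $D$ be a derivation of $\C$. Then
\begin{equation}\label{eq:der}
\partial\Big(\sum c_\lambda q^\lambda\Big)=\sum\big(Dc_\lambda+\phi(\lambda)c_\lambda\big)q^\lambda
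\end{equation}
is a continuous derivation of $\Lambda$ which preserves $\Lambda_0$. Equivalently, $\sigma=1+\epsilon\partial$ is a continuous ring homomorphism from $\Lambda$ to $\Lambda[\epsilon]:=\Lambda[\epsilon]/(\epsilon^2)$.

For an object $(L,\xi)$, let $\xi^\partial$ be the local system with fibres $\Lambda[\epsilon]$ and parallel transport
\[ \xi^\partial(\gamma)=\sigma(\xi(\gamma))\,\big(1+\epsilon\,\phi\theta(\gamma)\big). \]
This is multiplicative and homotopy invariant because $\theta|_L$ is closed. As a $\Lambda$-local system, $\xi^\partial$ is unitary of rank two, and there is an exact sequence
\begin{equation}\label{eq:ext}
0\to\xi\xrightarrow{\ \epsilon\ }\xi^\partial\to\xi\to0.
\end{equation}
Adjoin to $\F(X)$ an object $L^\partial=(L,\xi^\partial)$ for each $L$, using for it the same Floer and perturbation data as for $L$. The moduli spaces are unchanged, so we again have an $A_\infty$ category.

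For a chord $x$ put $A(x)=\theta(x)+h(x)\in\Rw$. Define a $\Q$-linear map
\[ \hom(L_0,L_1)\to\hom(L_0^\partial,L_1^\partial),\qquad f=c\,x\ \longmapsto\ f^\partial=\sigma(c)\big(1+\epsilon\,\phi A(x)\big)\,x, \]
where an element of $\Lambda[\epsilon]$ acts between the fibres by multiplication.

\begin{lem}\label{lem:functor}
We have $\mu^d(f_d^\partial,\dots,f_1^\partial)=\mu^d(f_d,\dots,f_1)^\partial$ for all $d\ge1$.
\end{lem}

\begin{proof}
Let $f_j=c_jx_j$, and let $u$ be a polygon contributing to \eqref{eq:mu}. Its oriented boundary consists of the arcs $\gamma_j$, the chords $x_1,\dots,x_d$, and the reverse of $x_0$. Since $\delta\theta=\omega$,
\begin{equation}\label{eq:stokes}
E(u)+A(x_0)=\sum_{j\ge0}\theta(\gamma_j)+\sum_{j\ge1}A(x_j)\qquad\text{in }\Rw.
\end{equation}
Put $c=\mathrm{sgn}(u)\prod_jc_j\prod_j\xi_j(\gamma_j)$. The contribution of $u$ to the coefficient of $x_0$ on the left-hand side is
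\[ q^{E(u)}\,\sigma(c)\,\Big(1+\epsilon\,\phi\Big(\sum_{j\ge0}\theta(\gamma_j)+\sum_{j\ge1}A(x_j)\Big)\Big). \]
Now $\sigma(q^{E(u)})=q^{E(u)}(1+\epsilon\,\phi(E(u)))$. By \eqref{eq:stokes}, the contribution is therefore equal to $\sigma(q^{E(u)}c)(1+\epsilon\,\phi A(x_0))$. Summing over $u$ and using continuity of $\sigma$ gives the right-hand side.
\end{proof}

\subsection{Characteristic classes}
Lemma \ref{lem:functor} says that $L\mapsto L^\partial$ is a strict $\Q$-linear functor. Hence
\[ \cM_\partial(L_0,L_1):=\hom(L_0,L_1^\partial) \]
is a $\Q$-linear $\F(X)$-bimodule, with structure maps $\mu(f_r^\partial,\dots,f_1^\partial,g,f_s',\dots,f_1')$. Each $f^\partial$ is $\Lambda[\epsilon]$-linear and reduces to $f$ modulo $\epsilon$. It follows that $\epsilon\cM_\partial$ and $\cM_\partial/\epsilon\cM_\partial$ are both strictly isomorphic to the diagonal. So $\cM_\partial$ is a jet bimodule. We write $\mathsf a_\partial$ and $\at_\partial$ for the associated operator and classes.

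Given $m\ge0$ derivations of the form \eqref{eq:der}, we obtain a homomorphism
\[ c_{\partial_1,\dots,\partial_m}:=\OC\circ p\circ\mathsf a_{\partial_1}\circ\dots\circ\mathsf a_{\partial_m}\circ\ch:\ K(X)\longrightarrow H^{n+m}(X;\Lambda). \]

\begin{prop}\label{prop:class}
\begin{enumerate}
\item For an object $(L,\xi)$ of $\F(X)$,
\[ c_{\partial_1,\dots,\partial_m}[L,\xi]=\pm\,i_!\big(a^{\partial_1}\cup\dots\cup a^{\partial_m}\big),\qquad\text{where}\quad a^\partial=\phi a_L+\frac{\partial\xi}{\xi}\in H^1(L;\Lambda_0). \]
\item For $E\in\F(X)^{perf}$ there is a $\Lambda$-linear map $\tau_E:\Hom^\bullet(E,E)\to H^{\bullet+n}(X;\Lambda)$ such that
\[ c_{\partial_1,\dots,\partial_m}[E]=\pm\,\tau_E\big(\at_{\partial_1}(E)\cdots\at_{\partial_m}(E)\big). \]
\end{enumerate}
\end{prop}

\begin{proof}
The complex $\cM_\partial(L,L)$ is the Floer complex with coefficients in $\Hom(\xi,\xi^\partial)$. By \eqref{eq:ext}, this local system is an extension of the constant system $\Lambda$ by itself. Its holonomy around a loop $\gamma$ is $1+\epsilon\,a^\partial(\gamma)$. By (F1), the map $\delta_L$ of Lemma \ref{lem:atiyah}(1) is the connecting map $H^\bullet(L;\Lambda)\to H^{\bullet+1}(L;\Lambda)$ of this extension, which is cup product with $\pm a^\partial$. Apply that lemma $m$ times, starting from $\ch(L)=\iota_L(1)$, and then use (F2). This gives (1).

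Part (2) follows from Lemma \ref{lem:atiyah}(2), with $\tau_E=\OC\circ p\circ\iota_E$.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

In this section we take $D=0$ in \eqref{eq:der}, and write $\partial_\phi$ for the resulting derivation. It maps $\Lambda_0$ into $\Lambda_{>0}$, because $\phi(0)=0$. Proposition \ref{prop:class}(1) therefore gives
\begin{equation}\label{eq:const}
\int_Xc_{\partial_{\phi_1},\dots,\partial_{\phi_n}}[L,\xi]\ \equiv\ \pm\,\langle\s(L),\phi_1\wedge\dots\wedge\phi_n\rangle\pmod{\Lambda_{>0}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that $\sum n_j[L_j]=0$ in $K(X)$. By \eqref{eq:const}, the rational number $\langle\sum n_j\s(L_j),\phi_1\wedge\dots\wedge\phi_n\rangle$ lies in $\Lambda_{>0}$, so it is zero. This holds for all $\phi_i$, so $\sum n_j\s(L_j)=0$. Thus $\s$ is well-defined.

If $\Omega\ne0$ on $L$, choose $e_1,\dots,e_n\in H^1(L;\Q)$ with $\Omega(e_1,\dots,e_n)=1$. For small $t_1,\dots,t_n\in\R$, multilinearity gives
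\begin{equation}\label{eq:polar}
\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}\ \s\Big(L\Big(\sum_{i\in I}t_ie_i\Big)\Big)=t_1\wedge\dots\wedge t_n.
\end{equation}
These elements generate $\ext^n\Rw$ as a group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a countable $\Q$-subspace $R_0\subset\R$ containing $P$, so large that $a_L$ takes values in $R_0/P$ and $\s(H\cap K^{br}(X))\subset\ext^n(R_0/P)$. Let $\bar\s$ be the composite of $\s$ with the projection to $\ext^n(\R/R_0)$. Then $\bar\s$ kills $H\cap K^{br}(X)$. For linear maps $\phi_i:\R/R_0\to\Q$ we have
\begin{equation}\label{eq:sbar}
\langle\bar\s(L(\alpha)),\phi_1\wedge\dots\wedge\phi_n\rangle=\Omega(\phi_1\alpha,\dots,\phi_n\alpha).
\end{equation}

(1) Suppose that a non-zero multiple of $[L(\alpha)]$ lies in $H$, so that $\bar\s(L(\alpha))=0$. By \eqref{eq:sbar}, $\Omega$ vanishes on the subspace
\[ W=\{\phi\alpha\ :\ \phi\in\Hom_\Q(\R/R_0,\Q)\}\subset H^1(L;\Q). \]
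In particular $W$ is a proper subspace. Choose a complement $\R=R_0\oplus R_1$, and write $\alpha=\alpha_0+\alpha_1$ accordingly. When $\alpha_1$ is expanded in a basis of $R_1$, its coefficients lie in $W$. Hence $\alpha\in\alpha_0+W\otimes\R$. There are only countably many pairs $(\alpha_0,W)$.

(2) Fix a basis of $H^1(L;\Q)$. Since $\R/R_0$ has dimension continuum, we can choose continuum many $\alpha$ whose coordinates, taken all together, are linearly independent modulo $R_0$. After multiplying each coordinate by a non-zero rational number, they lie in the given open set. By \eqref{eq:sbar}, the elements $\bar\s(L(\alpha))$ are non-zero. They involve pairwise disjoint subsets of a basis of $\R/R_0$, so they are linearly independent. Hence so are the classes $[L(\alpha)]$ modulo $H$.
\end{proof}

\begin{rmk}
The same proofs apply with $\Omega$ replaced by $\int_L\kappa\cup\alpha_1\cup\dots\cup\alpha_m$, for any $m\ge1$ and $\kappa\in H^{n-m}(X;\Q)$. One pairs $c_{\partial_{\phi_1},\dots,\partial_{\phi_m}}$ with $\kappa$. So Theorem \ref{thm:A} also applies, for instance, whenever $H_{n-1}(L;\Q)\to H_{n-1}(X;\Q)$ is non-zero.
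\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Let $r$ be the rank of $\s(z)$. Choose $\phi_1,\dots,\phi_r$ so that the matrix with entries $\langle\s(z),\phi_j\wedge\phi_k\rangle$ is invertible. By Proposition \ref{prop:class}(2), the homomorphisms $c_{\partial_{\phi_j},\partial_{\phi_k}}$ vanish on rigid objects. By \eqref{eq:const}, the matrix with entries $\int_Xc_{\partial_{\phi_j},\partial_{\phi_k}}[E]$ is then invertible over $\Lambda$. Up to sign, this is the Gram matrix of the classes $\at_{\partial_{\phi_j}}(E)$ for the $\Lambda$-bilinear form $\int_X\tau_E(x\cdot y)$ on $\Hom^1(E,E)$. So these $r$ classes are linearly independent.
\end{proof}

\section{Cobordisms of surfaces}\label{sec:cob}

From now on $X$ is a symplectic K3 surface.

\subsection{Invariance}\label{sec:inv}
Let $V\subset\C\times X$ be a cobordism, and $\lambda$ a primitive of the area form on $\C$. The restriction of the cochain $\lambda+\theta$ to $V$ is closed. It defines a class $a_V\in H^1(V;\Rw)$ which restricts to the action class on each end. The fundamental classes of the ends, taken with signs, sum to zero in $H_2(V)$. Evaluating $\phi_1a_V\cup\phi_2a_V$ on this relation shows that $\s$ is a cobordism invariant. The homology class and the Arf invariant are invariants of spin bordism in $X$. So the map in Theorem \ref{thm:C} is well-defined.

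\subsection{Immersed cobordisms}
We use the relative $h$-principle of Gromov and Lees, as stated in \cite[\S2.2]{RF}. Let $F:V\to W$ be a map to a symplectic manifold of twice the dimension, covered by a Lagrangian monomorphism which equals $dF$ near a closed set $A$. If $[F^*\omega_W]=0$ in $H^2(V,A;\R)$, then the monomorphism is homotopic relative to $A$ to the differential of a Lagrangian immersion.

\begin{lem}\label{lem:GL}
Let $W$ be a symplectic $6$-manifold with trivialised canonical bundle. Let $V$ be an oriented $3$-manifold with cylindrical ends, whose union we denote by $A$. Suppose that $F:V\to W$ is a graded Lagrangian immersion near $A$, compatibly with the orientation, and that $[F^*\omega_W]=0$ in $H^2(V,A;\R)$. Then $F|_A$ extends to a graded Lagrangian immersion of $V$.
\end{lem}

\begin{proof}
Consider the bundle over $V$ whose fibre consists of unitary isomorphisms $TV\otimes\C\to F^*TW$, together with a real lift of the argument of the determinant. The graded immersion gives a section near $A$. The fibre is homotopy equivalent to $SU(3)$, which is $2$-connected, so the section extends over $V$. Now apply the $h$-principle, and carry the grading along the homotopy.
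\end{proof}

\begin{lem}\label{lem:immersed}
Let $L^+$ and $L^-$ be finite collections of branes with the same total homology class, flux symbol and Arf invariant. Then there is an immersed graded spin Lagrangian cobordism between them, with disjoint embedded ends.
\end{lem}

\begin{proof}
Let $L$ be the abstract disjoint union of $L^+$ and the orientation reversal of $L^-$. Let $\pi:Z\to X$ be the homotopy fibre of the map $X\to K(\R,2)$ classifying $\omega$, where $\R$ is discrete. Since $\omega$ vanishes on $L$, the map $L\to X$ has a canonical lift $s:L\to Z$, for which $\pi^*[\omega]=0$ in $H^2(Z,L;\R)$. As $X$ is simply connected,
\[ \pi_2(Z)=\ker\big(\omega:H_2(X;\Z)\to\R\big),\qquad G:=\pi_1(Z)=\R/\omega(H_2(X;\Z)). \]
Up to an overall sign, $s_*:H_1(L)\to G$ sends a loop to the area of a disc bounding it.

The group $G$ is divisible, so its tensor product with any torsion group is zero. Hence
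\[ H_2(G;\Z)=\ext^2_\Z G=\ext^2\Rw. \]
Under this identification the image of $s_*[L]$ in $H_2(G;\Z)$ is $\s(L)$, which vanishes. By the Hopf exact sequence
\[ \pi_2(Z)\to H_2(Z;\Z)\to H_2(G;\Z)\to0, \]
the class $s_*[L]$ comes from $\pi_2(Z)$. That group injects into $H_2(X;\Z)$, where $[L]=0$. So $s_*[L]=0$.

Next, $H_1(Z;\Z/2)=G/2G=0$. The Atiyah--Hirzebruch spectral sequence then shows that the fundamental class and the Arf invariant embed $\Omega_2^{Spin}(Z)$ into $H_2(Z;\Z)\oplus\Z/2$. So $(L,s)$ bounds a spin $3$-manifold $V$ mapping to $Z$. Composing with $\pi$ and smoothing, we get a map $g:V\to X$ with $[g^*\omega]=0$ in $H^2(V,\partial V;\R)$.

Attach cylindrical ends to $V$. Map them to disjoint horizontal rays in $\C$, pointing right for $L^+$ and left for $L^-$, and extend this to a smooth map $V\to\C$. Together with $g$ it gives a map $F:V\to\C\times X$. The area form of $\C$ contributes nothing to the relative class of the symplectic form, because each component of $\partial V$ lies over a single point. Lemma \ref{lem:GL} now applies.
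\end{proof}

\subsection{Removing double points}
Each transverse double point of a graded Lagrangian $3$-manifold has two degrees, $k$ and $3-k$, according to the order of the sheets. If one of them is $1$, Lagrange surgery removes the double point and preserves the grading \cite[Lemma 2.13]{SeiG}. To handle the other degrees we use the following result.

\begin{thm}[{Eliashberg--Murphy \cite[Theorem 2.3]{EM}, in a special case}]\label{thm:EM}
Let $f:N\to\C^3\setminus\{0\}$ be a proper exact Lagrangian immersion of a connected manifold. Suppose that its self-intersections consist of an even number of transverse double points, that near $0$ it is the cone on a connected loose Legendrian in $S^5$, and that the complement of its image has infinite Gromov width. Then $f$ is connected to an embedding by a compactly supported Lagrangian regular homotopy.
\end{thm}

The next lemma is the local model behind \cite[Corollary 1.6]{EEMS}. We recall its construction in order to record the degree of the double point.

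\begin{lem}\label{lem:filling}
There is a properly embedded graded Lagrangian $\Delta\subset\C^3$ which, outside a compact set, is the cone on a loose Legendrian sphere $\Sigma\subset S^5$.
\end{lem}

\begin{proof}
Start with a Lagrangian plane, which is the cone on a Legendrian unknot. In a contact chart $J^1\R^2$ on $S^5$, we may take the front of the unknot to be a cusp edge with sheets $z_-(x)<z_+(x)$. After a Legendrian isotopy and a translation in $x$, we may assume that $z_+-z_-=\delta+|x|^2$ for $|x|\le2$, where $0<\delta<1$. The new unknot is still the link at infinity of an embedded Lagrangian copy of $\R^3$.

Identify the symplectization of the chart with $T^*(\R_{>0}\times\R^2)$, so that the two sheets of the cone are the graphs of $d(tz_\pm(x))$. Let $\chi\geq 0$ be a non-increasing function of $|x|$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $\rho(t)\ge0$ vanish until $t$ is large, equal $2\delta t$ for still larger $t$, and have derivative $\delta$ at exactly one point, where $\rho''>0$. Replace $tz_-$ by $tz_-+\rho(t)\chi(x)$.

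At infinity we now have the cone on a Legendrian sphere $\Sigma$, obtained by pushing the lower sheet through the upper one over a disc. This is a stabilization, so $\Sigma$ is loose \cite[\S2]{EEMS}. The double points are the critical points of
\[ t(z_+-z_-)-\rho(t)\chi(x). \]
For $|x|\ge2$ the $t$-derivative is positive, and for $0<|x|\le2$ the radial derivative is positive. So there is just one critical point, at $x=0$ and $\rho'(t)=\delta$, and it has Morse index $1$. The Maslov potential of the upper sheet of a cusp exceeds that of the lower sheet by one. The degrees of the double point are therefore $2$ and $1$. Graded surgery produces $\Delta$.
\end{proof}

\begin{prop}\label{prop:embed}
Let $V$ be a graded spin Lagrangian immersed in a symplectic $6$-manifold, whose self-intersections are finitely many transverse double points. Then $V$ can be changed, in arbitrarily small neighbourhoods of these points, into an embedded graded spin Lagrangian.
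\end{prop}

\begin{proof}
In a Darboux ball around a double point, $V$ is $\R^3\cup i\R^3$ with some pair of gradings. This configuration is invariant under scaling. So it is enough to find an embedded graded Lagrangian in $\C^3$ which agrees with it, gradings included, outside a compact set. The spin structure will then extend, since we are replacing two discs by an oriented $3$-manifold bounded by two spheres.

Let $N$ be $S^3$ with three points removed, and $A$ the union of its ends. Map two ends to the ends of the graded planes, and the third to the part near $0$ of the cone on $\Sigma$, graded as in $\Delta$. Do this compatibly with orientations. The map extends to $N\to\C^3\setminus\{0\}$ because the target is $4$-connected. Moreover $H^2(N,A;\R)\cong H_1(N;\R)=0$. Lemma \ref{lem:GL} gives a graded Lagrangian immersion $f$ of $N$, which we may take to have only transverse double points.

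We can arrange that their number is even. By \cite[Corollary 1.3]{EEMS} there is a Lagrangian immersion $S^3\to\C^3$ with exactly two double points. Place a small copy of it in a Darboux ball which meets $f(N)$ in a flat disc, so that it intersects this disc transversely and non-trivially. The number of intersection points is even. Surgery at one of them changes the parity of the total number of double points, and replaces $N$ by $N\#S^3$. The domain is still simply connected, so the grading extends.

Since $N$ is simply connected, $f$ is exact. Its image lies in the union of two planes and a bounded set, so the complement contains arbitrarily large balls. Theorem \ref{thm:EM} deforms $f$ to an embedding. The regular homotopy has compact support, so it carries the grading along without changing it on the ends. Finally, replace the cone near $0$ by a sufficiently small rescaling of $\Delta$.
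\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
An element of the kernel has the form $L^+-L^-$, as in Lemma \ref{lem:immersed}. After a compactly supported perturbation, the self-intersections of the cobordism given by that lemma are finitely many transverse double points. Proposition \ref{prop:embed} makes it embedded. Hence $L^+=L^-$ in $\Cob(X)$, which proves injectivity.

Suppose that $L$ is a brane of positive genus. The four-term combination in \eqref{eq:polar} has zero homology class and zero Arf invariant, so the image contains $\ext^2\Rw$. The difference between an even and an odd spin structure on $L$ gives the summand $\Z/2$.\qed

\begin{proof}[Proof of Corollary \ref{cor:converse}]
The case $m=0$ of Proposition \ref{prop:class}(1) shows that $\sum n_jL_j$ has zero homology class over $\Lambda$. The same is true over $\Z$, because $H_2(X;\Z)$ is torsion free. Its flux symbol vanishes by Theorem \ref{thm:B}. Now apply Theorem \ref{thm:C}.
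\end{proof}

\section{Local systems}\label{sec:loc}

\subsection{A converse to Abel's theorem}
The following lemma belongs to the circle of ideas in \cite{Gri}. Open sets and analytic functions are taken with respect to the valuation topology on $\Lambda$.

\begin{lem}\label{lem:abel}
Let $Y$ be a smooth connected projective surface over $\Lambda$ with $H^0(Y,\Omega^1)=0$. Let $h$ be an analytic function on an open neighbourhood $U$ of $y\in Y(\Lambda)$, with $dh(y)\ne0$. Then there are points $z_1,\dots,z_m,z_1',\dots,z_m'\in U$ such that
\[ \sum[\cO_{z_i}]=\sum[\cO_{z_i'}]\ \text{ in }K(Y),\qquad\text{but}\qquad\sum h(z_i)\ne\sum h(z_i'). \]
\end{lem}

\begin{proof}
Suppose not. We first show that, for each smooth connected projective curve $C\subset Y$, the form $dh|_{C\cap U}$ is the restriction of a regular $1$-form $\beta_C$ on $C$.

Take distinct points $z_i\in C\cap U$ and non-zero vectors $v_i\in T_{z_i}C$ such that $\sum\beta(v_i)=0$ for all $\beta\in H^0(C,\Omega^1)$. By Serre duality there is a rational function $f$ on $C$ whose only poles are simple poles at the $z_i$, with principal parts $v_i\in\cO_C(z_i)|_{z_i}=T_{z_i}C$. For small $t$, the fibre of $1/f$ over $t$ consists of points $z_i(t)\in U$ which depend analytically on $t$, with derivative $v_i$ at $t=0$. These fibres are linearly equivalent on $C$, so they have the same class in $K(Y)$. Hence $\sum h(z_i(t))$ is constant, and $\sum dh(v_i)=0$. Thus $dh$ vanishes on the kernel of the map
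\[ \bigoplus_{z\in C\cap U}T_zC\to H^0(C,\Omega^1)^*, \]
which gives $\beta_C$.

Next we show that $dh$ is algebraic. Take a general pencil of very ample curves $C_t$ through $y$, of genus $g$, and restrict to its smooth members. The spaces $H^0(C_t,\Omega^1)$ form an algebraic subbundle of the bundle of $2g$-jets of $1$-forms on $C_t$ at $y$. The jet of $dh|_{C_t}$ depends algebraically on $t$, since it involves only a finite Taylor polynomial of $h$. So $\beta_{C_t}$ depends algebraically on $t$. If $w$ is a rational vector field tangent to the pencil, it follows that $dh(w)$ agrees with a rational function on $U$ away from a proper Zariski-closed set. Using two pencils, we find a rational $1$-form $\beta$ and a dense Zariski-open set $Y^0$ with $dh=\beta$ on $U\cap Y^0$.

The form $\beta$ is non-zero, so it has a pole along some divisor. By Bertini's theorem there is a smooth connected curve $C$ which meets $U\cap Y^0$ and passes through a general point of this divisor in a general direction. Then $\beta|_C$ has a pole. But it agrees with the regular form $\beta_C$ at infinitely many points, a contradiction.
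\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}
(1) Let $\xi$ have algebraically independent holonomies $w_1,w_2\in\C^*$ on a basis of $H_1(T)$. Choose derivations $D_1,D_2$ of $\C$ with $D_jw_k=\delta_{jk}w_k$. Define $\partial_1,\partial_2$ by \eqref{eq:der}, with $\phi=0$. By Proposition \ref{prop:class}(1), the homomorphism $\int_Xc_{\partial_1,\partial_2}$ vanishes on every object with trivial local system, and takes the value $\pm1$ on $(T,\xi)$.

(2) Choose $\phi:\Rw\to\Q$ with $\phi a_T\ne0$. Let $\log:U_\Lambda\to\Lambda_{>0}$ be the homomorphism $c(1+x)\mapsto\log(1+x)$, for $c\in\C^*$ and $x\in\Lambda_{>0}$. For a brane with a unitary local system $\mathcal E$, put
\[ I(L,\mathcal E)=\int_L\phi a_L\cup\log\det\mathcal E\ \in\Lambda. \]
Both factors extend over a cobordism carrying a local system, the first by Section \ref{sec:inv}. So $I$ defines a homomorphism $\Cob^{loc}(X)\to\Lambda$.

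Let $Y$ be the mirror and $y$ the point corresponding to $T$. We use the following result of \cite[\S4.3 and \S5.3]{SS}. There is an analytic isomorphism $b$ from a neighbourhood $U$ of $y$ onto a neighbourhood of $0\in H^1(T;\Lambda_{>0})$, such that the equivalence takes $(T,\exp b(z))$ to $\cO_z$ for all $z\in U$. The function
\[ h(z)=I(T,\exp b(z))=\int_T\phi a_T\cup b(z) \]
is analytic, and $dh(y)\ne0$ because $\phi a_T\ne0$. Apply Lemma \ref{lem:abel}, and put $\xi_i=\exp b(z_i)$ and $\xi_i'=\exp b(z_i')$. The resulting combination vanishes in $K(X)\cong K(Y)$. Its image under $I$ is a non-zero element of the torsion-free group $\Lambda$.\qed

\end{document}
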